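\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sR}{{}^*\mathbb{R}}
\newcommand{\Ran}{\mathbb{R}_{\mathrm{an}}}
\newcommand{\RG}{\mathbb{R}_{\mathcal{G}}}
\DeclareMathOperator{\dcl}{dcl}

\title[Transexponential expansions]{Transexponential expansions of polynomially bounded o-minimal structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

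\begin{document}

\begin{abstract}
We prove that a polynomially bounded o-minimal expansion of the real field remains o-minimal when we adjoin a smooth solution of $A(e^x-c)=A(x)+1$ with positive derivative that is definable on one fundamental interval. We deduce that Szekeres's Abel function for $e^x-1$ is o-minimal on all of $(0,\infty)$, answering a question of Chernikov, Kaplan, and Padgett, and that this property characterizes it up to a constant. We also give one explicit transexponential function that can be added to every polynomially bounded o-minimal structure.
\end{abstract}

\maketitle

\section{Introduction}

The exponential function can be added to any o-minimal expansion of the real field without losing o-minimality \cite{Sp}. Van den Dries and Miller asked whether an o-minimal structure can be \textit{transexponential}, that is, define a function that eventually exceeds each iterate of $\exp$ \cite{DM94}. Chernikov, Kaplan, and Padgett recently showed that it can \cite{CKP}. They proved that $(\Ran, A|_{[1,\infty)})$ is o-minimal whenever $c\le 1$ and $A$ is a real analytic solution, with $A'>0$, of the Abel equation
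\begin{equation}\label{abel}
A(e^x-c)=A(x)+1.
\end{equation}
Here $\Ran$ is the real field with restricted analytic functions, and the transexponential function is the inverse of $A$.

Two o-minimal structures need not have a common o-minimal expansion \cite{RSW}, so this theorem does not tell us which other structures admit such a function. The difficulty already appears for the classical solution of \eqref{abel} with $c=1$. Szekeres constructed an analytic solution $A_*$ on $(0,\infty)$, the only one up to a constant whose derivative is completely monotone \cite{Sz}. Its behavior at the fixed point $0$ is described by a divergent series, and the o-minimality of the real field expanded by $A_*$ on all of $(0,\infty)$ is left open in \cite[Example 1.6]{CKP}.

The proof in \cite{CKP} has two parts:
\begin{enumerate}
\item Show that square systems of equations have finitely many regular zeros.
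\item Pass from this finiteness to o-minimality.
\end{enumerate}
Both parts are carried out there for analytic functions. We carry them out over an arbitrary polynomially bounded structure, and for Abel functions that are only smooth (by which we mean $C^\infty$). The following condition describes what we need to know about $A$ on a fundamental interval.

\begin{defn}\label{pe}
Let $\cR$ be an expansion of the real field. A function $f$ on a compact interval is piecewise exponential over $\cR$ if, after removing finitely many points, on each remaining open interval $I$ we have
$$f(x)=G\big(x,e^{h_1(x)},\dots,e^{h_p(x)}\big),$$
where $h_1,\dots,h_p:I\to\RR$ and $G:I\times(0,\infty)^p\to\RR$ are smooth and definable in $\cR$.
\end{defn}

In particular, a smooth function definable in $\cR$ is piecewise exponential over $\cR$, with $p=0$. Our main result is the following.

\begin{theorem}\label{main}
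Let $\cR$ be a polynomially bounded o-minimal expansion of the real field. Let $b,c\in\RR$ be such that $e^x-c>x$ for all $x\ge b$. Let $A$ be smooth on an open interval containing $[b,\infty)$, and suppose that $A'>0$ and \eqref{abel} hold on $[b,\infty)$. If $A|_{[b,\,e^b-c]}$ is piecewise exponential over $\cR$, then $(\cR,\exp,A|_{[b,\infty)})$ is o-minimal.
\end{theorem}

Let $\RG$ be the real field with multisummable series \cite{DS}. Applying Theorem \ref{main} over $\RG$ answers the question about $A_*$.

\begin{theorem}\label{szekeres}
If $\cR$ is a polynomially bounded o-minimal expansion of $\RG$, then $(\cR,A_*)$ is o-minimal, where $A_*$ has domain $(0,\infty)$. Conversely, if a solution of $A(e^x-1)=A(x)+1$ on $(0,\infty)$ is definable in some o-minimal expansion of the real field, then it differs from $A_*$ by a constant.
\end{theorem}

Since Theorem \ref{main} does not require analyticity, we can also choose $A$ without reference to $\cR$.

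\begin{theorem}\label{universal}
There is an explicit smooth solution $U:\RR\to\RR$ of $U(e^x)=U(x)+1$ such that $(\cR,U)$ is o-minimal and transexponential for every polynomially bounded o-minimal expansion $\cR$ of the real field. Moreover, each such $\cR$ has continuum many transexponential o-minimal expansions, no two of which have a common o-minimal expansion.
\end{theorem}

\subsection{Outline}

In Section 2, we estimate the iterated logarithmic derivatives of the inverse of $A$. We use them to show that the coefficients of a polynomial interpolating $A$ near an infinite point $s$, together with $s$ itself, determine many elements of widely separated sizes.

In Section 3, we carry out Part (2) for any o-minimal structure and any smooth function. The main step is Lemma \ref{uniform}, in which a minimax argument gives a uniform bound on the number of regular zeros in a family.

In Section 4, we carry out Part (1) and prove Theorem \ref{main}. In Section 5, we prove Theorems \ref{szekeres} and \ref{universal}.

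\subsection{Background and earlier work}

Kneser constructed an analytic solution of \eqref{abel} for $c=0$ \cite{Kn}. Boshernitzan showed that its inverse lies in a Hardy field, and introduced the sequence of logarithmic derivatives that we use \cite{Bo}. Padgett found the asymptotics of this sequence for Kneser's function and used it as a change of basis that exposes dominant terms \cite[Sections 2 and 3]{Pa}. Lemma \ref{logder} gives the form of these asymptotics that we need for smooth solutions.

The plan of Section 4 is that of \cite{CKP}: induct on the number of groups of nearby arguments, remove exponentials by Khovanskii's method \cite{Kh}, and treat separated groups by Hermite interpolation. For Part (2), the authors of \cite{CKP} use Lion's uniform finiteness theorem for analytic functions \cite{Li} and Wilkie's theorem of the complement \cite{Wi}. We prove the uniform bound directly, and we use the version of Wilkie's theorem due to Karpinski and Macintyre \cite{KM}. None of the results of \cite{CKP} is needed in our proofs.

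Throughout, ``definable'' means definable with parameters in the o-minimal structure $\cR$. We use $C^k$ cell decomposition and the fact that definable closure $\dcl$ is a pregeometry. We also use the following two results.

\begin{fact}[{\cite[4.22]{DM96}}]\label{zeroset}
For each $k\ge1$, every closed definable subset of $\RR^n$ is the zero set of a definable $C^k$ function on $\RR^n$.
\end{fact}

\begin{fact}[{\cite[Proposition 5.2]{Mi}}]\label{miller}
If $\cR$ is polynomially bounded and $f:\RR^{n+1}\to\RR$ is definable, then there is $N\in\NN$ such that for each $a\in\RR^n$ we have $|f(a,x)|\le x^N$ for all large enough $x$.
\end{fact}

\section{Basic properties of \texorpdfstring{$A$}{A} and its inverse}

In this section and in Section 4, $\cR$, $b$, $c$, and $A$ are as in Theorem \ref{main}. Let $g(x)=e^x-c$ and $L(x)=\log(x+c)$, and write $g^k$ and $L^k$ for their iterates. Note that $g^k(b)\to\infty$. Let $T$ be the inverse of $A|_{[b,\infty)}$, so that
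$$T(t+1)=e^{T(t)}-c \qquad\text{and}\qquad T'(t+1)=e^{T(t)}T'(t).$$
Relations between functions in this section are asserted for all large enough arguments.

\begin{lemma}\label{growth}
Let $k\ge1$ and $\epsilon>0$.
\begin{enumerate}
\item $T'$ is bounded below by a positive constant.
\item $|T^{(k)}(t)|\le e^{\epsilon T(t)}$ and $|A^{(k)}(x)|\le e^{\epsilon x}$.
\item $A(x)=O(L^k(x))$. In particular, $T$ is transexponential.
\end{enumerate}
\end{lemma}

\begin{proof}
Once $T(t)\ge0$, we have $T'(t+1)\ge T'(t)$. So $T'$ is bounded below by its minimum on an interval of length one, which gives (1).

For (2), let $N(t)=\max(1,|T'(t)|,\dots,|T^{(k)}(t)|)$. Differentiating the equation for $T$ up to $k$ times gives $N(t+1)\le Ce^{T(t)}N(t)^k$ for a constant $C\ge1$. So $\rho:=(\log N)/T\ge 0$ satisfies
$$\rho(t+1)\le\eta(t)\big(1+\rho(t)\big),\qquad\text{where }\eta(t)=\frac{\log C+kT(t)}{T(t+1)}\to0.$$
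Since $\eta\le1/2$ eventually, $\rho$ is bounded, and then the same inequality shows that $\rho\to0$. This is the bound for $T$. The bound for $A$ follows from it and (1), because $A^{(k)}\circ T$ is a polynomial in $1/T',T',\dots,T^{(k)}$.

By (1), $A'$ is bounded, so $A(x)=O(x)$. Now (3) follows from $A(x)=A(L^k(x))+k$.
\end{proof}

\subsection{Logarithmic derivatives}

The functions $T$ and $T'$ have asymptotically equal logarithms, so their sizes do not help us to tell them apart. We therefore pass to a different sequence.

\begin{defn}
Let $E_0=T+c$ and $E_{d+1}=E_d'/E_d$ for $d\in\NN$.
\end{defn}

\begin{lemma}\label{logder}
Each $E_d$ is defined and positive, and $\log E_d(t)\sim L^{d+1}(T(t))$.
\end{lemma}

\begin{proof}
Write $T_n(t)=T(t-n)=L^n(T(t))$, so that $T_n'=e^{T_{n+1}}T_{n+1}'$. Let $\cO_n$ be the ring of smooth germs $f$ such that $f^{(k)}=O(e^{\epsilon T_{n+1}})$ for all $k\in\NN$ and $\epsilon>0$. By Lemma \ref{growth}, it contains $T_{n+1}'$ and $1/T_{n+1}'$. Call a germ \textit{negligible} if it and all its derivatives tend to $0$.

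If $f\in\cO_n$, then $f/T_n'$ is negligible. Indeed, $f/T_n'$ lies in $e^{-T_{n+1}}\cO_n$, and this set is closed under differentiation and consists of germs tending to $0$.

We claim that for $d\ge1$ we have $E_d=T_d'(1+\nu_d)$ with $\nu_d$ negligible. In the base case, $E_1=T_1'$. If the claim holds for $d$, then since $T_d'=e^{T_{d+1}}e^{T_{d+2}}T_{d+2}'$,
$$E_{d+1}=T_{d+1}'+\left(T_{d+2}'+\frac{T_{d+2}''}{T_{d+2}'}+\frac{\nu_d'}{1+\nu_d}\right).$$
The expression in parentheses lies in $\cO_{d+1}$, so its quotient by $T_{d+1}'$ is negligible. This proves the claim.

For $d\ge1$ we now have $\log E_d=T_{d+1}+\log T_{d+1}'+o(1)\sim T_{d+1}$ by Lemma \ref{growth}. Finally, $\log E_0=T_1$.
\end{proof}

Next we express the $E_d$ in terms of the derivatives of $A$. Let $\theta=(x+c)\frac{d}{dx}$, and for $k\ge1$ let
$$v_k=\theta^kA\qquad\text{and}\qquad w_k=v_k\circ T.$$
Since $A=A\circ L+1$, we have $v_k=A^{(k)}\circ L$. So by Lemma \ref{growth},
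\begin{equation}\label{vk}
|v_k(x)|\le(x+c)^\epsilon\qquad\text{for each }\epsilon>0.
\end{equation}

\begin{lemma}\label{formula}
We have $E_1=1/w_1$, and for $d\ge2$,
$$E_d\in B_d:=\ZZ\big[E_1^{\pm1},\dots,E_{d-1}^{\pm1},w_2,\dots,w_d\big].$$
\end{lemma}

\begin{proof}
The chain rule gives $w_1=(T+c)/T'=1/E_1$ and $w_k'=E_1w_{k+1}$. So $E_2=-E_1^2w_2\in B_2$. Suppose $E_d\in B_d$. Since $E_j'=E_jE_{j+1}$, differentiation maps $B_d$ into $B_d[w_{d+1}]$. So $E_{d+1}=E_d'/E_d\in B_{d+1}$.
\end{proof}

\subsection{Separated scales at infinite points}

Let $\sR$ be an ultrapower of $\RR$, with all its functions and relations, by a nonprincipal ultrafilter on $\NN$. For $y,z\in\sR$, we write $y\sim z$ if $y/z-1$ is infinitesimal. The next lemma says that the sizes found in Lemma \ref{logder} survive interpolation.

\begin{lemma}\label{interp}
Let $s\in\sR$ be positive and infinite, let $I\ni s$ be a closed interval of finite length in $\sR$, and let $D\ge2$ be an integer. Suppose $P\in\sR[X]$ has degree less than $D$, and $A-P$ has at least $D$ zeros in $I$, counted with multiplicity. Then the field generated over $\RR$ by $s$ and the coefficients of $P$ contains positive elements $z_0,\dots,z_{D-1}$ with $\log z_d\sim L^{d+1}(s)$.
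\end{lemma}

\begin{proof}
Consider the convex subring of $\sR$ and its maximal ideal
$$O=\{z:|z|\le s^\epsilon\text{ for all real }\epsilon>0\},\qquad
\mathfrak m=\{z:|z|\le s^{-\epsilon}\text{ for some real }\epsilon>0\}.$$
By \eqref{vk}, $v_k(y)\in O$ for all $y\in I$ and $k\ge 1$. The operators $\theta,\dots,\theta^k$ have the same $\ZZ$-span as the operators $(x+c)^j\frac{d^j}{dx^j}$ with $1\le j\le k$. Hence $\max_I|A^{(D)}|\in s^{-D}O$.

By Rolle's theorem, $(A-P)^{(j)}$ has a zero in $I$ for each $j<D$. Also $(A-P)^{(D)}=A^{(D)}$. Since $I$ has finite length, integrating gives $(A-P)^{(j)}(s)\in s^{-D}O$. So $(s+c)^j(A-P)^{(j)}(s)\in\mathfrak m$ for $j<D$, and therefore
$$\tilde v_k:=(\theta^kP)(s)\equiv v_k(s)\pmod{\mathfrak m}\qquad\text{for }1\le k<D.$$

Let $t=A(s)$, so that $w_k(t)=v_k(s)$. For $d\ge1$, Lemma \ref{logder} shows that $E_d(t)$ is infinite and is a unit of $O$. Let $z_0=s+c$ and $z_1=1/\tilde v_1$. For $2\le d<D$, define $z_d$ by substituting $z_1,\dots,z_{d-1},\tilde v_2,\dots,\tilde v_d$ for $E_1,\dots,E_{d-1},w_2,\dots,w_d$ in an expression for $E_d$ given by Lemma \ref{formula}. By induction on $d\ge1$, we have $z_d\equiv E_d(t)\pmod{\mathfrak m}$, and so $z_d$ is a unit of $O$ with $z_d\sim E_d(t)$. Now apply Lemma \ref{logder}.
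\end{proof}

The following standard observation is the only place where we use polynomial boundedness. We compute $\dcl$ in $\sR$, viewed as an elementary extension of $\cR$, and always over $\RR$.

\begin{lemma}\label{indep}
Let $y_0,\dots,y_D\in\sR$ be positive and infinite, with $y_{j+1}>y_j^N$ for all $j<D$ and $N\in\NN$. Then $y_0,\dots,y_D$ are $\dcl$-independent.
\end{lemma}

\begin{proof}
Let $K_j=\dcl(y_0,\dots,y_{j-1})$, an elementary substructure of $\sR$. We show by induction that $y_j>K_j$. This is clear for $K_0=\RR$. Suppose $y_j>K_j$, and write an element of $K_{j+1}$ as $f(a,y_j)$ with $f$ definable and $a$ a tuple from $K_j$. By Fact \ref{miller}, there are $N\in\NN$ and $x_0\in K_j$ with $|f(a,x)|\le x^N$ for all $x>x_0$. So $|f(a,y_j)|\le y_j^N<y_{j+1}$.
\end{proof}

\section{From finitely many regular zeros to o-minimality}

In this section, $\cR$ is any o-minimal expansion of the real field. Let $\Phi$ be a set of smooth functions, each on an open interval, that is closed under differentiation.

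\begin{defn}\label{systems}
Let $\varphi_1,\dots,\varphi_N\in\Phi$, and for $x\in\RR^n$ let
$$\iota(x)=\big(x,\varphi_1(x_{i_1}),\dots,\varphi_N(x_{i_N})\big).$$
A $\Phi$-map of class $C^k$ is a map $F=G\circ\iota$ with domain $\iota^{-1}(W)$, where $G$ is a definable $C^k$ map on a definable open set $W\subseteq\RR^{n+N}$. A $\Phi$-system is a $\Phi$-map of class $C^1$ with values in $\RR^n$. A zero of a $\Phi$-system is regular if the Jacobian matrix there is invertible.
\end{defn}

We assume that no entry of $\iota$ is repeated. The partial derivatives of a $\Phi$-map of class $C^k$ are $\Phi$-maps of class $C^{k-1}$, with a longer $\iota$. A definable $C^k$ function of $\Phi$-maps of class $C^k$ is again such a map. In particular, we may restrict a $\Phi$-map to the set where another one is nonzero.

We will use Sard's theorem in the following form.

\begin{rmk}\label{sard}
Let $H(y,a)$ be a $C^1$ map from an open subset of $\RR^n\times\RR^e$ to $\RR^n$ that is a submersion at each of its zeros. Then for almost every $a$, all zeros of $H(\cdot,a)$ are regular. Indeed, $H^{-1}(0)$ is a $C^1$ manifold of dimension $e$, and we may take any regular value of its projection to $\RR^e$.
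\end{rmk}

\begin{lemma}\label{smoothing}
Suppose the $\Phi$-system $G\circ\iota$ has infinitely many regular zeros, and let $k\ge 1$. Then there is a definable $C^k$ map $G^*$ on a definable open set $W^*\subseteq W$ such that the $\Phi$-system $G^*\circ\iota$ has infinitely many regular zeros.
\end{lemma}

\begin{proof}
Partition $G^{-1}(0)$ into $C^k$ cells. Some cell $C$ contains $\iota(x)$ for infinitely many regular zeros $x$. After permuting coordinates, $C$ is the graph of a $C^k$ map on an open set. So $C$ is the zero set of a definable $C^k$ submersion $H$ on a definable open set $W^*\subseteq W$. Since $G$ vanishes on $C$, we have $\ker DH\subseteq\ker DG$ at each point of $C$. Hence $D(H\circ\iota)(x)$ is injective for each of our zeros $x$. So $x$ is a regular zero of the system given by some $n$ components of $H$, and one choice of components works for infinitely many $x$.
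\end{proof}

\subsection{Uniform bounds}

We now show that finiteness for all systems forces a uniform bound in each family. The idea is to measure the cost of fitting $N$ zeros into one fiber. The least possible cost is always determined by a bounded number of those zeros.

\begin{lemma}\label{uniform}
Suppose every $\Phi$-system has finitely many regular zeros. Let $F:\RR^n\times\RR^d\to\RR^n$ be a $\Phi$-map of class $C^3$. Then the number of regular zeros of $F(\cdot,p)$ is bounded independently of $p\in\RR^d$.
\end{lemma}

\begin{proof}
Adjoin a variable $w$ to $x$, and adjoin the equation $w\det D_xF=1$ to $F$. After this change, $F$ is of class $C^2$ and every zero of every $F(\cdot,p)$ is regular. So $V=F^{-1}(0)$ is closed, and the projection $\pi:V\to\RR^d$ is a local diffeomorphism. We must bound the size of its fibers.

For a polynomial $Q(x,p)$ of degree at most $2d+1$, let
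$$\psi=(1+|x|^2+|p|^2)^{d+1}+Q,\qquad
\Delta\psi=D_p\psi-D_x\psi\,(D_xF)^{-1}D_pF.$$
Then $\psi$ is proper and bounded below. If $x(p)$ is a local branch of $V$, then $\Delta\psi$ is the gradient of $p\mapsto\psi(x(p),p)$. For $1\le j\le d+1$, consider the following equations in $x^1,\dots,x^j\in\RR^n$, $p\in\RR^d$, $\lambda\in\RR^j$, and $\rho\in\RR$:
\begin{equation}\label{critical}
F(x^i,p)=0,\qquad \sum_i\lambda_i=1,\qquad \psi(x^i,p)=\rho,\qquad \sum_i\lambda_i\Delta\psi(x^i,p)=0.
\end{equation}
Here $i$ runs over $1,\dots,j$. There are $jn+d+j+1$ equations and as many unknowns. So \eqref{critical} is a $\Phi$-system on the open set where the $x^i$ are distinct and the matrices $D_xF(x^i,p)$ are invertible.

We check that \eqref{critical} is a submersion at its zeros when the coefficients of $Q$ are also treated as variables. The first two groups of equations do not involve $Q$, and their differential is surjective. A polynomial of degree at most $2d+1$ can have arbitrary values and gradients at $d+1$ distinct points, and some $\lambda_i$ is nonzero. So the differential of the last two groups with respect to $Q$ alone is surjective. By Remark \ref{sard}, we may fix $Q$ so that, for each $j$, all zeros of \eqref{critical} are regular. By hypothesis, only finitely many values of $\rho$ then occur in these zeros.

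Suppose the fibers of $\pi$ are not bounded in size. For $N\ge1$, let
$$\rho_N=\inf\Big\{\max_{i\le N}\psi(x^i,p):(x^1,p),\dots,(x^N,p)\text{ are distinct points of }V\Big\}.$$
Each set $V\cap\{\psi\le\rho\}$ is compact, so it is covered by finitely many open subsets of $V$ on which $\pi$ is injective. Hence $\rho_N\to\infty$. The infimum is attained, because local injectivity of $\pi$ prevents two distinct points of a fiber from converging to the same point.

Take a minimizing configuration over a point $p$, and extend its $N$ points to local branches $x^i(\cdot)$ of $V$. These branches remain distinct near $p$, so $p$ is a local minimum of $\max_i\psi(x^i(\cdot),\cdot)$. It follows that $0$ lies in the convex hull of
$$\{\Delta\psi(x^i,p):\psi(x^i,p)=\rho_N\},$$
since otherwise all the functions attaining the maximum would strictly decrease in a common direction. By Carath\'eodory's theorem, $0$ is a convex combination of at most $d+1$ of these vectors. So $\rho_N$ occurs as $\rho$ in a zero of \eqref{critical} for some $j\le d+1$. This contradicts $\rho_N\to\infty$.
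\end{proof}

To bound connected components, we use a familiar argument from Morse theory.

\begin{lemma}\label{morse}
Let $f:\RR^n\to[0,\infty)$ be $C^2$, and suppose $f^{-1}(0)$ has at least $N$ connected components. Then for some $\lambda>0$ and $a\in\RR^n$, the gradient of $h(x)=\lambda f(x)+|x-a|^2$ has at least $N$ regular zeros.
\end{lemma}

\begin{proof}
Split $f^{-1}(0)$ into $N$ disjoint nonempty closed sets. Choose disjoint open neighborhoods $U_i$ of these sets, and zeros $z_i\in U_i$ of $f$. Let $B$ be an open ball about $0$ of radius $r>2+\max_i|z_i|$. Since $f$ is positive on the compact sets $\partial U_i\cap\overline B$, we may choose $\lambda$ with $\lambda f\ge(r-1)^2$ on each of them. For $|a|<1$, we then have $h\ge(r-1)^2>h(z_i)$ on the boundary of $U_i\cap B$. So $h$ has a critical point in each $U_i\cap B$. By Remark \ref{sard}, all zeros of $\nabla h$ are regular for almost every $a$.
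\end{proof}

\subsection{The criterion}

\begin{fact}[{\cite[Theorem 1]{KM}}]\label{km}
For $n\ge1$, let $\cS_n$ be a collection of subsets of $\RR^n$. Suppose that:
\begin{enumerate}
\item $\cS=(\cS_n)$ contains the semialgebraic sets and is closed under finite intersections, products, and linear bijections.
\item For each $X\in\cS_n$, the sets $X\cap E$, with $E\subseteq\RR^n$ an affine subspace, have a bounded number of connected components.
\item For each $X\in\cS_n$ there is $m\ge n$ such that, for every $k$, $X$ is the projection of the zero set of a $C^k$ function $\RR^m\to\RR$ whose graph and zero set are in $\cS$.
\end{enumerate}
Then the expansion of the real field by all sets in $\cS$ is o-minimal.
\end{fact}

\begin{prop}\label{criterion}
Let $\varphi:\RR\to\RR$ be smooth, and let $\Phi=\{\varphi^{(k)}:k\in\NN\}$. If every $\Phi$-system has finitely many regular zeros, then $(\cR,\varphi)$ is o-minimal.
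\end{prop}

\begin{proof}
Let $\cS$ consist of the coordinate projections of sets $\iota^{-1}(Y)$, with $\iota$ as in Definition \ref{systems} and $Y$ definable. Then $\cS$ contains the definable sets and the graphs of all $\Phi$-maps. Condition (1) of Fact \ref{km} follows by introducing extra variables.

A definable set $Y$ is a finite union of locally closed definable sets. So it is the projection of a closed definable set $Y'$ with one more coordinate: for each piece $C$, use the reciprocal of the distance to $\overline C\setminus C$ as the new coordinate, or $0$ if $C$ is closed. By Fact \ref{zeroset}, $Y'$ is the zero set of a definable $C^k$ function $G_k$. Thus $\iota^{-1}(Y)$ is the projection of the zero set of the $\Phi$-map $G_k(\iota(x),w)$. This gives (3).

For (2), write $X$ as the projection of the zero set of a $\Phi$-map $f:\RR^m\to\RR$ of class $C^4$. Write $E$ as the zero set of an affine map $\ell:\RR^n\to\RR^n$. Then $X\cap E$ is the projection of the zero set of $f^2+|\ell|^2$. The gradient in $x$ of
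$$\lambda\big(f(x)^2+|\ell(x_1,\dots,x_n)|^2\big)+|x-a|^2$$
is a $\Phi$-map of class $C^3$ in $x$, $\lambda$, $a$, and the coefficients of $\ell$. By Lemmas \ref{uniform} and \ref{morse}, the number of components of that zero set is bounded independently of $\ell$. Projecting does not increase this number.
\end{proof}

\section{Finiteness of regular zeros}

We return to the setting of Theorem \ref{main}. Let $\Phi$ consist of $\exp$ and the functions $A^{(k)}|_{(b,\infty)}$ for $k\in\NN$. We call a variable $x_j$ an \textit{$A$-argument} of a $\Phi$-system if some $A^{(k)}(x_j)$ is an entry of $\iota$.

\begin{defn}
A $\Phi$-system is an $m$-system if its $A$-arguments can be partitioned into at most $m$ blocks so that, for some real $C$, the following hold on $W$: every $A$-argument is greater than $b$, and any two in the same block differ by less than $C$.
\end{defn}

Our goal is to show, by induction on $m$, that every $m$-system has finitely many regular zeros. Reducing the number of blocks will introduce new exponentials, so we first show how to remove exponentials without changing the blocks.

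\subsection{Removing exponentials}

\begin{lemma}\label{noexp}
If some $m$-system has infinitely many regular zeros, then so does some $m$-system in which $\exp$ does not appear.
\end{lemma}

\begin{proof}
Let $F=G\circ\iota$ have infinitely many regular zeros, and suppose $e^{x_1}$ is an entry of $\iota$. It suffices to remove this one entry. By Lemma \ref{smoothing}, we may assume that $G$ is $C^3$. We may also assume that the coordinate corresponding to $e^{x_1}$ is positive on $W$.

Replace $e^{x_1}$ by a new variable $z$, and write $y=(x,z)$. This gives $\tilde\iota(y)$ and $\tilde F=G\circ\tilde\iota$, with $F(x)=\tilde F(x,e^{x_1})$. Let $J(y)$ be the determinant of the matrix obtained from $D_x\tilde F$ by adding $z\,\partial_z\tilde F$ to its first column, so that $J(x,e^{x_1})=\det DF(x)$. Then
$$V=\{y:\tilde F(y)=0,\ J(y)\ne0\}$$
is a one-dimensional manifold. The regular zeros of $F$ correspond to the zeros of $\log z-x_1$ on $V$. Because $J\neq0$, no nonzero tangent vector to $V$ satisfies $dz=z\,dx_1$. So $\log z-x_1$ has no critical points on $V$, and it has at most one zero on each component. Hence $V$ has infinitely many components.

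By Fact \ref{zeroset}, there is a definable $C^3$ function $h$ whose zero set is the complement of $W$. For $a\in\RR^{n+1}$, let
$$\psi_a(y)=|y-a|^2+h(\tilde\iota(y))^{-2}+J(y)^{-2}.$$
The sublevel sets of $\psi_a$ in $V$ are compact. Indeed, they are bounded, and at any limit point $y$ all $A$-arguments are at least $b$, so $\tilde\iota$ extends continuously to $y$. The bound on $\psi_a$ then gives $\tilde\iota(y)\in W$ and $J(y)\ne0$, so $y\in V$. Thus $\psi_a$ attains a minimum on each component of $V$.

Let $\eta$ be the vector of signed $n\times n$ minors of $D\tilde F$, a nowhere zero tangent vector field on $V$. Let $\Psi_a=D\psi_a\cdot\eta$. Then $(\tilde F,\Psi_a)$, restricted to $\{J\ne0\}$, is an $m$-system with the same blocks as $F$, and $e^{x_1}$ does not appear in it. It has a zero on each component of $V$. Since $D\tilde F$ has rank $n$ on $V$ and $D_a\Psi_a=-2\eta\ne0$, Remark \ref{sard} gives an $a$ for which all these zeros are regular.
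\end{proof}

\subsection{Reducing the number of blocks}

A system has infinitely many regular zeros if and only if it has a \textit{nonstandard} one, meaning one in $\sR^n\setminus\RR^n$. We will change systems by the following substitution.

\begin{rmk}\label{subst}
Suppose $u(x)$ is a $C^1$ map with $H(x,u(x))=0$ and $D_uH$ invertible, and suppose $\tilde F(x,u(x))=F(x)$. If $\xi$ is a regular zero of $F$, then $(\xi,u(\xi))$ is a regular zero of $(\tilde F,H)$. Indeed, if $(v,v')$ is in the kernel of its Jacobian, then $v'=Du(\xi)v$ and $DF(\xi)v=0$.
\end{rmk}

Let $\xi$ be a regular zero in $\sR^n$ of a $\Phi$-system, and let $x_j$ be an $A$-argument. Each of the following operations produces a $\Phi$-system with a regular zero extending $\xi$, in which $x_j$ is no longer an $A$-argument.
\begin{enumerate}
\item \textit{Descent.} Suppose $\xi_j>g(b)$. Restrict to $x_j>g(b)$, and adjoin a variable $u>b$ with the equation $e^u-c=x_j$. Since $A=A\circ L+1$, we may rewrite each $A^{(k)}(x_j)$ as a polynomial in $1/(x_j+c)$ and $A(u),\dots,A^{(k)}(u)$. The new $A$-argument $u$ has the value $L(\xi_j)$.

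\item \textit{Deletion.} Suppose $b<\xi_j\le g(b)$, and apply Definition \ref{pe} to $A|_{[b,g(b)]}$. If $\xi_j$ lies in one of the open intervals $I$, restrict to $x_j\in I$ and adjoin variables $u_i$ with the equations $u_i=h_i(x_j)$. We may then rewrite each $A^{(k)}(x_j)$ as a smooth definable function of $x_j,e^{u_1},\dots,e^{u_p}$. Otherwise $\xi_j$ is a real number, and we replace each $A^{(k)}$, applied to $x_j$, by its tangent line at $\xi_j$. This changes neither the value nor the Jacobian of the system at $\xi$.
\end{enumerate}

\begin{prop}\label{finite}
For each $m\in\NN$, every $m$-system has finitely many regular zeros.
\end{prop}

\begin{proof}
We use induction on $m$. Suppose the statement fails for $m$ and holds below $m$. By Lemma \ref{noexp}, there is an $m$-system $F$ without exponentials that has a nonstandard regular zero $\xi$. If $m=0$, then $F$ is definable, so its regular zeros form a discrete definable set, which is finite. So $m\ge1$, and by induction $F$ has exactly $m$ nonempty blocks. For $i=1,\dots,m$, let $s_i$ be the value at $\xi$ of one argument in the $i$th block. We divide into three cases.

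First, suppose some $s_i$ is finite. Then all arguments in the $i$th block are finite at $\xi$. Finitely many descents bring each of them into $(b,g(b)]$, where we can delete it. The result is an $(m-1)$-system with a nonstandard regular zero, a contradiction.

Second, suppose all the $s_i$ are infinite, and $L^k(s_i)-L^l(s_j)$ is finite for some $i\ne j$ and $k,l\in\NN$. Apply $k$ descents to each argument in the $i$th block and $l$ descents to each argument in the $j$th block. Since $L$ does not increase distances between positive infinite elements, the values of the new arguments are all within some real distance $C$ of each other. Adding these inequalities to the domain merges the two blocks. Again we get an $(m-1)$-system with a nonstandard regular zero.

Third, suppose that neither of these cases holds. Then any two of the elements
\begin{equation}\label{scales}
L^k(s_i),\qquad 1\le i\le m,\ k\ge1,
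\end{equation}
with different pairs $(i,k)$, have infinite or infinitesimal ratio. For a fixed $i$, this is clear. For $i\ne j$, if $L^k(s_i)/L^l(s_j)$ were neither infinite nor infinitesimal, then $L^{k+1}(s_i)-L^{l+1}(s_j)$ would be finite.

Let $r$ be the largest order of a derivative of $A$ in $F$. Suppose the arguments in the $i$th block take $p_i$ distinct values at $\xi$, and let $D_i=(r+2)p_i$. Let $P_i\in\sR[X]$ be the polynomial of degree less than $D_i$ whose derivatives of orders $0,\dots,r+1$ agree with those of $A$ at these values. Let $\gamma$ be the tuple of all coefficients of $P_1,\dots,P_m$. It has length $D=D_1+\cdots+D_m$.

In $F$, replace $A^{(k)}(x_j)$ by $P_i^{(k)}(x_j)$ for each $x_j$ in the $i$th block, for every $i$ and $k$. The new map has the same value and Jacobian at $\xi$ as $F$, and it is definable over $\gamma$ in the language of $\cR$. Its regular zeros form a discrete definable set, which is finite by o-minimality. So all coordinates of $\xi$, and in particular all the $s_i$, lie in $\dcl(\gamma)$.

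By Lemma \ref{interp}, $\dcl(\gamma)$ now contains positive elements $z_{i,d}$ with
$$\log z_{i,d}\sim L^{d+1}(s_i)\qquad\text{for }1\le i\le m\text{ and }0\le d<D_i.$$
We may assume that $s_1$ is the least of the $s_i$. Then $\dcl(\gamma)$ also contains the positive infinite element $P_1(s_1)=A(s_1)$. By Lemma \ref{growth}(3), its logarithm is infinitesimal relative to every element of \eqref{scales}. So these $D+1$ elements, listed in increasing order, satisfy the hypothesis of Lemma \ref{indep}. They are therefore $\dcl$-independent, which is impossible because they lie in the definable closure of $D$ elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\varphi(x)=A(b+1+x^2)$. Each $\varphi^{(k)}(x_j)$ is a polynomial in $x_j$ and the derivatives of $A$ at $u_j=b+1+x_j^2$. By Remark \ref{subst}, any system built from the derivatives of $\varphi$ can be changed into an $m$-system for some $m$, with each $u_j$ in its own block, and with at least as many regular zeros. So $(\cR,\varphi)$ is o-minimal by Propositions \ref{finite} and \ref{criterion}.

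This structure defines $A|_{[b+1,\infty)}$. For $x\ge b+1$, the number $g(x)$ is the unique $y\ge b+1$ with $A(y)=A(x)+1$. So the structure defines $\exp$ on a half-line, and hence on $\RR$. Finally, it defines $A|_{[b,\infty)}$, since $A=A\circ g^k-k$ and $g^k(b)\ge b+1$ for some $k$.
\end{proof}

\section{Two Abel functions}

\subsection{Szekeres's function}

In this subsection, $c=1$. Then $g(x)=e^x-1$ is an increasing bijection of $(0,\infty)$, and $L^k(x)\to0$ for every $x>0$. About Szekeres's function, we need only that it is a real analytic solution of \eqref{abel} on $(0,\infty)$ with $A_*'>0$ and
\begin{equation}\label{limit}
\lim_{x\to0^+}x^2A_*'(x)=2;
\end{equation}
see \cite{Sz} and \cite[Example 1.6]{CKP}. We also need two results about summability. The first is \'Ecalle's theorem on Fatou coordinates, applied to the parabolic germ $g$.

\begin{fact}[\cite{Ec}; see also \cite{DuS}]\label{ecalle}
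There is a real formal power series $\hat f$, Borel summable in the positive real direction, whose sum $f$ is such that
$$B(x)=-\frac2x+\frac13\log x+f(x)$$
satisfies $B(g(x))=B(x)+1$ for all small enough $x>0$.
\end{fact}

\begin{fact}[\cite{DS}]\label{rg}
The structure $\RG$ is o-minimal and polynomially bounded, and it expands $\Ran$. If a real power series is Borel summable in the positive real direction, then its sum is smooth and definable in $\RG$ on some interval $[0,\delta]$ with $\delta>0$.
\end{fact}

\begin{lemma}\label{unique}
Let $A$ solve \eqref{abel} on $(0,\infty)$. Suppose $A$ is $C^1$ on some interval $(0,\delta)$, and $x^2A'(x)$ has a limit in $[-\infty,\infty]$ as $x\to0^+$. Then $A-A_*$ is constant.
\end{lemma}

\begin{proof}
By \eqref{abel}, $A$ is $C^1$ on $(0,\infty)$, and $q=A'/A_*'$ satisfies $q\circ L=q$. By \eqref{limit}, $q$ has a limit at $0^+$. Since $q(x)=q(L^k(x))$ for all $k$, the function $q$ is constant. So $A-qA_*$ is constant, and \eqref{abel} forces $q=1$.
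\end{proof}

\begin{proof}[Proof of Theorem \ref{szekeres}]
Let $\cR$ be a polynomially bounded o-minimal expansion of $\RG$. Since $A_*$ is analytic, its restriction to each compact subinterval of $(0,\infty)$ is definable in $\cR$. By Theorem \ref{main} with $b=c=1$, the structure $\cR'=(\cR,\exp,A_*|_{[1,\infty)})$ is o-minimal.

Extend the function $B$ of Fact \ref{ecalle} from a small interval to $(0,\infty)$ using \eqref{abel}. Since $f$ is smooth at $0$, we have $x^2B'(x)\to2$. So $B-A_*$ is constant by Lemma \ref{unique}. By Fact \ref{rg}, $\cR'$ defines $B$, and hence $A_*$, on some interval $(0,\delta]$. It also defines $A_*$ on $[\delta,\infty)$. So $(\cR,A_*)$ is a reduct of $\cR'$, and it is o-minimal.

Conversely, suppose a solution $A$ on $(0,\infty)$ is definable in an o-minimal expansion of the real field. By cell decomposition and the monotonicity theorem, it satisfies the hypotheses of Lemma \ref{unique}.
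\end{proof}

\begin{cor}
One o-minimal structure defines the gamma function on $(0,\infty)$, the Riemann zeta function on $(1,\infty)$, and the flow $(t,x)\mapsto A_*^{-1}(A_*(x)+t)$ of fractional iterates of $e^x-1$ on $\RR\times(0,\infty)$.
\end{cor}

\begin{proof}
By \cite{RSS}, there is a polynomially bounded o-minimal expansion $\cR$ of $\RG$ such that $(\cR,\exp)$ defines the first two functions. The structure $(\cR,A_*)$ defines $\exp$, and it is o-minimal by Theorem \ref{szekeres}.
\end{proof}

\subsection{A function that can be added to every polynomially bounded structure}

Now let $b=c=0$. Define a smooth function $\chi$ by $\chi(y)=1$ for $y\le0$, $\chi(y)=0$ for $y\ge1$, and
$$\chi(y)=\left(1+\exp\left(\frac1{1-y}-\frac1y\right)\right)^{-1}\qquad\text{for }0<y<1.$$
Let $M=\max|\chi'|$, and note that $M\ge1$. For $0<\epsilon<1/M$, define
$$U_\epsilon(x)=x+\chi(x/\epsilon)\,(e^x-1-x)\qquad\text{for }x\le1.$$
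Thus $U_\epsilon(x)=e^x-1$ for $x\le0$, and $U_\epsilon(x)=x$ on $[\epsilon,1]$. In particular, the equation $U_\epsilon(e^x)=U_\epsilon(x)+1$ holds on $[\log\epsilon,0]$. We extend $U_\epsilon$ to $\RR$ by requiring this equation for all $x\ge0$. The old and new formulas agree on an interval to the left of $1$, so the extension is smooth.

The equation holds so far only for $x\ge\log\epsilon$. To make it hold on all of $\RR$, we redefine $U_\epsilon$ on $(-\infty,0)$ by $U_\epsilon(x)=U_\epsilon(e^x)-1$. This does not change $U_\epsilon$ on $[\log\epsilon,\infty)$, and it preserves smoothness.

\begin{proof}[Proof of Theorem \ref{universal}]
On $[0,\epsilon]$ we have $0\le e^x-1-x\le\epsilon^2$, so $U_\epsilon'\ge1-M\epsilon>0$ there. Hence $U_\epsilon'>0$ on $[0,1]$, and then on $[0,\infty)$ by the Abel equation. On $(0,\epsilon)$ we have
$$U_\epsilon(x)=x+\frac{e^x-1-x}{1+e^{h(x)}},\qquad\text{where }h(x)=\frac{\epsilon}{\epsilon-x}-\frac\epsilon x.$$
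So $U_\epsilon|_{[0,1]}$ is piecewise exponential over the real field, and therefore over every $\cR$. If $\cR$ is polynomially bounded and o-minimal, then $(\cR,\exp,U_\epsilon|_{[0,\infty)})$ is o-minimal by Theorem \ref{main}. This structure defines all of $U_\epsilon$. So $(\cR,U_\epsilon)$ is o-minimal, and it is transexponential by Lemma \ref{growth}(3). We may take $U=U_\epsilon$ for any one $\epsilon$.

Finally, let $0<\epsilon<\epsilon'<1/M$. The difference $U_{\epsilon'}-U_\epsilon$ is invariant under $\exp$. It vanishes at $1$, and it is positive at $\epsilon$. So its zero set and the complement of its zero set are both unbounded above. Hence no o-minimal structure defines both $U_\epsilon$ and $U_{\epsilon'}$.
\end{proof}

\begin{rmk}
The last paragraph shows that Theorem \ref{main} fails if we drop polynomial boundedness: take $\cR$ to be the real field expanded by $U_{\epsilon'}$, and take $A=U_\epsilon$. Note also that $U_\epsilon$ fails to be analytic at $\epsilon$, and so at every point of the orbit of $\epsilon$ under $\exp$. Thus the structures in Theorem \ref{universal} do not have analytic cell decomposition.
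\end{rmk}

\end{document}
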